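\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}
\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}{\z@}{.4\linespacing\@plus.4\linespacing}{-.5em}{\normalfont\bfseries}}
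\makeatother

\title{Sprinkling and connectivity in amenable transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an amenable transitive graph with $p_{\rm c}(G)<1$, and let $X$ be any spanning subgraph of $G$ whose components are all infinite. We prove that the union of $X$ with a Bernoulli bond percolation of arbitrarily small positive density is almost surely connected. This answers a question of Benjamini and Tassion, who proved the statement for $\Z^d$. No invariance of $X$ and no condition on the growth of $G$ is required. Consequently, this property characterizes the one-ended amenable graphs among all infinite transitive graphs. The proof combines a coalescence bound for sprinkled clusters with a rewiring argument that moves the edges between clusters onto the path of a random walk.
\end{abstract}

\maketitle

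\section{Introduction}
A set $X$ of edges of an infinite graph is \emph{everywhere percolating} if no vertex lies in a finite component of $X$. Benjamini, H\"aggstr\"om and Schramm~\cite{BHS} studied the effect of adding to such a set a Bernoulli percolation of small density. They showed that on $\Z^2$ the result is almost surely connected, and Benjamini and Tassion~\cite{BT} proved the same on $\Z^d$ for all $d\ge2$. Recently Coupier, Henry, Jahnel and K\"oppl~\cite{CHJK}, building on an argument of Contreras and Hirschi, gave a short proof on $\Z^d$ that allows dependent sprinkling. They compare the number of components with a coalescent, in which each added edge between two components removes one of a limited supply of separations.

On nonamenable transitive graphs the statement is false~\cite{BLPS}. Benjamini and Tassion asked whether it holds on every amenable transitive graph with $p_{\rm c}<1$, and proposed graphs of polynomial growth as a first case~\cite[Question~3]{BT}. If $X$ is random with an invariant law, the argument of Burton and Keane~\cite{BK} applies. For a fixed $X$, however, that argument only concerns most vertices of a F{\o}lner set, and $X$ may be designed to protect the others. The proofs on $\Z^d$ reach all vertices because boundaries of boxes are connected and have polynomial size. Both properties fail in general. The method of~\cite{BT} has been adapted to Bernoulli clusters on graphs of slow growth~\cite{CMT,EH}, but we know of no earlier answer to the question as posed.

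\paragraph{Main results.}
We answer the question affirmatively (Theorem~\ref{thm:main}). It follows that sprinkling connects all everywhere percolating subgraphs of a transitive graph exactly when the graph is amenable and has one end (Corollary~\ref{cor:char}). The connections can moreover be found within a distance that does not depend on $X$ (Corollary~\ref{cor:local}).

\paragraph{Outline.}
Section~\ref{sec:set} gives the statements and describes the method and its sources. All proofs are in Section~\ref{sec:proofs}. The coalescence and rewiring lemmas of Section~\ref{sec:rewire} are used throughout. Section~\ref{sec:slow} treats graphs of slow growth, and Sections~\ref{sec:walks}--\ref{sec:final} treat all others.

\section{Setting and main results}\label{sec:set}
\subsection{Setting}
Throughout, $G=(V,E)$ is an infinite, connected, vertex-transitive graph of finite degree $D$. We write $B(v,r)$ for the ball of radius $r$ around $v$, $\Vol(r)$ for its cardinality, and $\partial A$ for the set of edges with exactly one endpoint in $A\subset V$. Paths may repeat vertices and edges.

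\paragraph{Amenability and ends.}
The graph is \emph{amenable} if $|\partial A|/|A|$ has infimum zero over finite nonempty sets $A$. It is \emph{one-ended} if deleting finitely many edges never leaves two infinite components. A transitive graph has one, two or infinitely many ends. In the second case $p_{\rm c}(G)=1$, and in the third case $G$ is nonamenable~\cite{LP}. Thus amenable transitive graphs with $p_{\rm c}(G)<1$ are one-ended.

\paragraph{Sprinkling.}
Let $(U_e)_{e\in E}$ be independent and uniform on $(0,1)$. For $X\subset E$ and $p\in[0,1]$ put
\[
\omega_p:=X\cup\{e\in E\colon U_e\le p\}.
\]
Edges outside $\omega_p$ are \emph{closed}, and the components of $(V,\omega_p)$ are its \emph{clusters}.

\subsection{Results}
\begin{theorem}[Connectivity]\label{thm:main}
Let $G$ be amenable and one-ended. For every everywhere percolating $X\subset E$ and every $\eps\in(0,1]$, the graph $(V,\omega_\eps)$ is almost surely connected.
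\end{theorem}

Neither assumption on $G$ can be dropped.

\begin{corollary}[Characterization]\label{cor:char}
The conclusion of Theorem~\ref{thm:main} holds for a transitive graph $G$ if and only if $G$ is amenable and one-ended.
\end{corollary}

\begin{corollary}[Local connectivity]\label{cor:local}
Let $G$ be amenable and one-ended. For all $\eps,\eta\in(0,1)$ and $r\ge1$ there is $R<\infty$ such that, for every everywhere percolating $X$ and every $v\in V$,
\[
\P\big(\text{all vertices of $B(v,r)$ are connected in $\omega_\eps$ inside $B(v,R)$}\big)\ge1-\eta .
\]
\end{corollary}

The proof measures the distance between two vertices by the expected number of closed edges that one has to cross between them. It uses a version of the coalescence count of~\cite{CHJK}: if few vertices are marked, then few added edges can merge two marked clusters. In~\cite{CHJK} the merging edges are located on the boundary of a box. Here a rewiring argument locates them on any prescribed path that stays close to the marked vertices (Lemma~\ref{lem:rewire}). Applied to random walks on many time scales, this shows that a walk can travel a large distance only by spreading over a large set (Proposition~\ref{prop:cost}).

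We deduce that in suitable F{\o}lner sets the distance from a uniform vertex to a typical one has an exponential tail. The exponent is small at first. It improves when the steps of the walk are built from one F{\o}lner set and the walk runs in a much larger one, because a remote vertex then has many disjoint routes, and a further sprinkling shortens one of them (Proposition~\ref{prop:improve}). After finitely many such levels the exponent is so large that every large cluster keeps growing until it meets any other.

\subsection{Discussion}
\paragraph{Sources of the method.}
The coalescent appears in~\cite{CHJK}, and Lemma~\ref{lem:rewire} loosely resembles the rewiring along paths towards a root that is used there in a Burton--Keane argument. The count in Lemma~\ref{lem:coal} also underlies the sampling lemma of Karger, Klein and Tarjan~\cite{KKT}. Two-arm estimates for distant vertices go back to~\cite{AKN,Cerf}, and Hermon and Hutchcroft~\cite{HH} combined such estimates with random walks. Lemma~\ref{lem:cell} is a version of the sublinear expanders of Koml\'os and Szemer\'edi~\cite{KS}; see also~\cite{LG}. Section~\ref{sec:slow} uses the cutset argument of~\cite{Timar} and the entropy inequality of~\cite{BDKY}, the latter much as in~\cite{EH}. Second moments over random paths, as in Lemma~\ref{lem:ball}, are classical~\cite{BPP}. The last part of the proof is related in spirit to~\cite{DERST}.

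\paragraph{Further questions.}
Corollary~\ref{cor:local} gives no bound on $R$. We also do not address whether $p_{\rm c}(\omega_\eps)<1$, which is known on $\Z^d$~\cite{BT}, or whether the sprinkling may be locally dependent as in~\cite{CHJK}.

\section{Proofs}\label{sec:proofs}
Until the proofs of the corollaries, $G$ is amenable and one-ended. Constants $c,C>0$ may change from line to line and, unless stated otherwise, depend only on $G$. They never depend on $X$.

\subsection{Preliminaries}
We use the following standard facts.
\begin{enumerate}[(F1)]
\item The automorphism group of $G$ is unimodular~\cite{SW}. Thus it has a Haar measure $dg$ that gives mass one to $\{g\colon gv=w\}$ for all $v,w\in V$.
\item If $A$ is finite and $\Vol(r)\ge2|A|$, then $|\partial A|\ge c|A|/r$~\cite{CSC,LP}.
\item Either $G$ is quasi-isometric to a Cayley graph of a nilpotent group, or $\Vol(r)\ge cr^4$ for all $r$. In the second case the $t$-step transition probabilities of the lazy simple random walk are at most $Ct^{-2}$. See~\cite[Sections~5 and~14]{Woess}.
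\item Let $P$ be a Markov kernel, reversible with respect to $\pi$. If $\sum_{y\in A}\pi(y)P(y,A^c)\ge\phi\,\pi(A)$ for all subsets $A$ of a finite set $\Omega$, then $\langle f,(I-P)f\rangle\ge\phi^2\|f\|^2/2$ in $\ell^2(\pi)$ for all $f$ supported in $\Omega$. If the state space is finite and the assumption holds for all sets of at most half the total mass, then the spectral gap is at least $\phi^2/2$. These are Cheeger's inequalities~\cite[Chapter~6]{LP}.
\end{enumerate}

\paragraph{Distances.}
Fix a connected \emph{ambient set} $\Lambda\subset V$, equal to $V$ unless specified. All paths and clusters are taken inside $\Lambda$. For vertices or sets $v,w$ let $H_p(v,w)$ be the least number of edges outside $\omega_p$ on a path from $v$ to $w$, and put
\[
d_p(v,w):=\E H_p(v,w),\qquad K_p(v,a):=\{w\colon H_p(v,w)\le a\},\qquad\calC_p(v):=K_p(v,0).
\]
Then $d_p$ is a pseudometric, and it decreases when $p$ or $\Lambda$ increases. We write $\diam_p\gamma$ for the $d_p$-diameter of a path $\gamma$.

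For $S\subset\Lambda$ define $H^S_p\le H_p$ in the same way, but without counting the edges that have an endpoint in $S$. If $\Lambda$ is finite, the event $\{K_p(v,a)=S\}$ depends only on these edges, so it is independent of $H_p^S$. On this event, cutting a path at its last or first visit to $S$ gives
\begin{equation}\label{eq:fresh}
H_p(v,w)\le a+1+H_p^S(S,w)\qquad\text{and}\qquad H_p(w,S\cup A)\le1+H_p^S(w,A).
\end{equation}
The first inequality implies that $H:=H_p(v,A)$ satisfies
\begin{equation}\label{eq:tail}
\P(H\ge a+b)\le\P(H\ge a)\,\P(H\ge b)\qquad\text{for all integers }a,b\ge0 .
\end{equation}
This extends to infinite $\Lambda$ by exhaustion. In particular $\E H\le1/\P(H=0)$, and $\|H\|_{L^2}\le C(\E H+1)$ with an absolute constant.

\subsection{Coalescence and rewiring}\label{sec:rewire}
In this subsection $X\subset E$ is arbitrary. Fix a finite nonempty set $\calT\subset\Lambda$ of \emph{terminals}. An edge is a \emph{junction at $p$} if its endpoints lie in distinct clusters of $\omega_p$ that both contain a terminal. When a terminal $o$ is distinguished, we put $N_p:=|\calC_p(o)\cap\calT|$, and we call a junction \emph{rooted} if one of its two clusters is $\calC_p(o)$.

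\begin{lemma}[Coalescence]\label{lem:coal}
If $k$ clusters of $X$ meet $\calT$, then for every $N\ge1$,
\[
\sum_e\int_0^1\P(e\text{ is a junction at }p)\,dp\le k-1,\qquad
\sum_e\int_0^1\P(e\text{ is a rooted junction at }p,\ N_p\le N)\,dp\le N .
\]
\end{lemma}
\begin{proof}
The first integral is at most the probability that $e$, when it is added at time $U_e$, merges two clusters containing terminals. There are at most $k-1$ such mergers. A merger involving the cluster of $o$ increases $N_p$, which gives the second bound.
\end{proof}

Suppose that a path stays close to the terminals and passes from the territory of one cluster to that of another. We wish to produce a junction on the path by connecting two consecutive vertices to their nearest terminals. The difficulty is that the opened edges may be hard to recognize afterwards. We therefore open them during a short period in which no relevant distance changes.

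\begin{lemma}[Rewiring]\label{lem:rewire}
Let $T,L\ge1$ be integers, $\delta\in(0,1)$ and $M:=(8TL/\delta)^{2L+1}$. Let $\gamma=(v_0,\dots,v_t)$ be a path with $t\le T$ and $H_0(v_i,\calT)\le L$ for all $i$.
\begin{enumerate}[(i)]
\item We have
\[
\P\big(H_\delta(v_0,v_t)>H_0(v_0,\calT)+H_0(v_t,\calT)\big)\le M\sum_{e\in\gamma}\int_0^\delta\P(e\text{ is a junction at }p)\,dp .
\]
\item If $v_0\in\calC_0(o)$, then for every $N\ge1$,
\begin{align*}
\P(N_\delta\le N)\le{}& M\int_0^\delta\P\big(v_t\in\calC_p(o),\ N_p\le N\big)\,dp\\
&+M\sum_{e\in\gamma}\int_0^\delta\P(e\text{ is a rooted junction at }p,\ N_p\le N)\,dp .
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: A quiet period.} Define
\[
m_p(v):=H_p(v,\calT),\qquad A_p:=\{w\in\calT\colon H_p(v_0,w)\le m_0(v_0)\},\qquad a_p(v):=H_p(v,A_p).
\]
Both $m_p$ and $a_p$ are nonincreasing in $p$, and $m_p\le a_p$, with equality at $v_0$. The nonnegative integer $\sum_i\big(m_p(v_i)+\min\{a_p(v_i),L+1\}\big)$ is smaller than $J:=(T+1)(2L+1)+1$. Fix $u\in[0,1]$ and put $p_j:=(j+u)\delta/(J+1)$ for $0\le j\le J$. Then at least one of the periods $[p,q]=[p_j,p_{j+1}]$ is \emph{quiet}, meaning that no term of the sum changes during it.

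\emph{Step 2: Geodesics.} Let $[p,q]$ be quiet, and let $\calS:=\{v\colon a_q(v)=m_q(v)\}$. This is a union of clusters of $\omega_q$ and contains $v_0$. By a fixed rule, choose an $H_p$-geodesic $\gamma_i$ from $v_i$ to $A_p$ if $v_i\in\calS$, and from $v_i$ to $\calT$ otherwise. As the period is quiet, $\gamma_i$ has $m_q(v_i)\le L$ edges outside $\omega_p$. Hence it is also an $H_q$-geodesic to $\calT$, and these edges lie outside $\omega_q$. It runs through a chain of distinct clusters of $\omega_q$, of which only the last contains terminals.

If $v_i\in\calS$, then $\gamma_i\subset\calS$, since every final segment of $\gamma_i$ is a geodesic to $\calT$ that ends in $A_q$. If $v_i\notin\calS$, then $\gamma_i$ avoids $\calS$, since a vertex $w\in\gamma_i\cap\calS$ would give $a_q(v_i)\le H_q(v_i,w)+m_q(w)=m_q(v_i)$.

\emph{Step 3: The modification.} Fix $[p,q]$ and $i$, and let $\calE_i$ be the event that the period is quiet, $v_i\in\calS$ and $v_{i+1}\notin\calS$. On $\calE_i$, add the set $O$ of closed edges of $\gamma_i$ and $\gamma_{i+1}$ to $\omega_q$, leaving $\omega_p$ unchanged. By Step~2, the edge $\{v_i,v_{i+1}\}$ becomes a junction at $q$. In the new configuration, $O$ is exactly the set of edges of $\omega_q\setminus\omega_p$ whose removal from $\omega_q$ separates $v_i$ or $v_{i+1}$ from $\calT$. Indeed, the edges of $O$ are the links of the two chains, and no other edge of $\omega_q\setminus\omega_p$ lies on $\gamma_i\cup\gamma_{i+1}$. So different values of $O$ have disjoint images. Summing over these values and using $|O|\le2L$, we get
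\[
\P(\calE_i)\le(q-p)^{-2L}\,\P(\{v_i,v_{i+1}\}\text{ is a junction at }q).
\]

\emph{Step 4: Conclusion.} If $v_t\in\calS$, then $H_q(v_0,v_t)\le m_0(v_0)+m_0(v_t)$. Thus, on the event in (i), some $\calE_i$ occurs for some period. Sum over $i$ and the periods, and average over $u$. Since $J+1\le8TL$, this gives (i).

In (ii) we have $A_q=\calC_q(o)\cap\calT$. The junction of Step~3 is therefore rooted, and the modification does not change $N_q\le N_\delta$. It remains to consider a quiet period with $v_t\in\calS$. Here we open only the closed edges of $\gamma_t$. This puts $v_t$ into $\calC_q(o)$ without changing $N_q$, and the opened edges are recovered as before.
\end{proof}

Given $\omega_p$, the configuration $\omega_{p+\delta}$ dominates the union of $\omega_p$ with an independent percolation of density $\delta$. We may thus apply both lemmas with $\omega_p$ in the role of $X$. The \emph{load} of a measure on paths is the supremum, over edges $e$, of the integral of the number of traversals of $e$.

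\begin{lemma}[Shortcuts]\label{lem:short}
Let $\nu$ be a measure on paths whose lengths and load are at most an integer $T\ge2$. Let $L\ge1$, $p+\delta\le1$ and $r(v):=\E H_p(v,\calT)$. The paths on which $r\le L$, and which contain vertices $y,z$ with $d_{p+\delta}(y,z)>r(y)+r(z)+1$, have total measure at most
\[
|\calT|\exp\big(CL\log^2(TL/\delta)\big).
\]
\end{lemma}
\begin{proof}
Consider such a path. Since $H_{p+\delta}(y,z)\le T$, the event $H_{p+\delta}(y,z)>H_p(y,\calT)+H_p(z,\calT)$ has probability at least $1/T$. By~\eqref{eq:tail} and Markov's inequality, there is an integer $L'\le CL\log T$ such that $H_p(\cdot,\calT)\le L'$ along the whole path with probability at least $1-1/(2T)$. Apply Lemma~\ref{lem:rewire}(i), conditionally on $\omega_p$, to the segment between $y$ and $z$. It shows that the expected junction integrals of the edges of the path sum to at least $1/(2TM)$, where $M=(8TL'/\delta)^{2L'+1}$. Integrating against $\nu$ and using Lemma~\ref{lem:coal} bounds the measure in question by $2T^2M|\calT|$.
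\end{proof}

From now on $X$ is everywhere percolating.

\subsection{Graphs of slow growth}\label{sec:slow}
\begin{proposition}\label{prop:slow}
Theorem~\ref{thm:main} holds if $\Vol(r)\le\exp(r^{1/20})$ for infinitely many integers $r$.
\end{proposition}
\begin{proof}
Let $r$ be a large such integer and $t:=\lfloor\sqrt r/10\rfloor$, so that $\log\Vol(r)\le Ct^{1/10}$.

\emph{Step 1: Boundaries are locally large.} Let $A,A'$ be disjoint infinite connected sets, and let $y\in A$ and $y'\in A'$ be neighbors. We claim that $B(y,3t)$ contains at least $k:=\lfloor ct^{1/5}\rfloor$ edges of $\partial A$.

Suppose that the first alternative of (F3) holds. Finitely generated nilpotent groups are finitely presented, so the cycles of $G$ are generated modulo two by those of length at most some constant. Call these cycles short. Link two edges of $\partial A$ if they lie on a common short cycle, and let $\Pi$ be the component of $\{y,y'\}$ under this relation. Then $\Pi$ meets every short cycle, and hence every cycle, in an even number of edges. So $\Pi$ is the boundary of a vertex set, and $A$ and $A'$ lie on opposite sides. As $G$ is one-ended, $\Pi$ is infinite. It therefore has at least $ct$ edges in $B(y,3t)$.

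In the second alternative, let $P$ be the lazy simple random walk and $h_j$ the entropy of $P^j(v,\cdot)$. Since $h_t\le\log\Vol(r)$, there is $j<t$ with $h_{j+1}-h_j\le Ct^{-9/10}$. This increment is the $P(v,\cdot)$-average over $w$ of the relative entropy of $P^j(w,\cdot)$ with respect to $P^{j+1}(v,\cdot)$. By Pinsker's inequality, the laws at time $j$ of walks from adjacent vertices differ by at most $Ct^{-9/20}$ in total variation.

Let $m:=\lfloor t^{2/5}\rfloor$, and choose distinct $v_1,\dots,v_m\in A\cap B(y,m)$ and $v_1',\dots,v_m'\in A'\cap B(y',m)$. The laws at time $j$ from $v_i$ and $v_i'$ differ by at most $1/2$. Hence the probabilities that these two walks cross $\partial A$ by time $j$ sum to at least $1/2$. By the symmetry of $P$, the expected total number of visits of the $2m$ walks to any vertex is at most $\sum_{s\ge0}\min\{1,Cms^{-2}\}\le C\sqrt m$. So at least $c\sqrt m$ edges of $\partial A$ lie within their reach, which proves the claim.

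\emph{Step 2: Coalescence.} Fix a vertex $o$, and let $1+f_R(p)$ be the expected number of clusters of $\omega_p$ that meet $B(o,R)$. If there are several such clusters, each has a boundary edge inside $B(o,R)$, and hence $k$ boundary edges inside $B(o,R+3t)$. Lemma~\ref{lem:coal} with $\calT=B(o,R+3t)$, applied given $\omega_p$, yields
\[
f_{R+3t}(p)\ge\tfrac12k\delta\,f_R(p+\delta).
\]
Take $\delta=4/k$ and iterate $\lfloor\eps k/4\rfloor$ times. For fixed $R$ and large $r$ we obtain $f_R(\eps)\le2^{-\lfloor\eps k/4\rfloor}\Vol(r)$, which tends to zero. So $f_R(\eps)=0$ for every $R$.
\end{proof}

In the remaining case, (F2) gives the following bound, which we assume from now on:
\begin{equation}\label{eq:iso}
|\partial A|\ge c|A|(\log2|A|)^{-20}\qquad\text{for all finite nonempty }A\subset V.
\end{equation}

\subsection{Random walks in F{\o}lner sets}\label{sec:walks}
\paragraph{Step laws.}
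Let $\mm$ be a reversal-invariant measure on paths that gives mass one to the paths starting at each vertex, and let $\Gamma(y,z)$ be the mass of the paths from $y$ to $z$. We call $\mm$ a \emph{step law of range $\Delta$} if its paths have length at most $\Delta$, its load is at most $2\Delta$, the kernel $\Gamma$ is positive semidefinite, and
\[
b(A):=\Gamma(A,V\setminus A)\ge|\partial A|/(4D)\qquad\text{for all finite }A.
\]
Note that $b(A)\le2\Delta|\partial A|$. One step of the lazy simple random walk is a step law of range one. Concatenating $T$ steps of $\mm$ gives a step law of range $T\Delta$, because $I-\Gamma^T\ge I-\Gamma$.

\begin{lemma}[Cells]\label{lem:cell}
Let $\lambda\le1/6$, and let $F_0$ be finite and nonempty with $b(F_0)\le\lambda|F_0|$. There is a nonempty $F\subset F_0$ with $b(F)\le2\lambda|F|$ such that, for all nonempty $A\subset F$,
\begin{align}
2\Gamma(A,F\setminus A)&\ge b(A)-2\lambda|A|,\label{eq:cell1}\\
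\Gamma(A,F\setminus A)&\ge c|A|(\log2|A|)^{-22}\qquad\text{if }|A|\le|F|/2.\label{eq:cell2}
\end{align}
\end{lemma}
\begin{proof}
Let $g(m):=1+1/\log(em)\in(1,2]$, and let $F\subset F_0$ minimize $b(F)/(|F|g(|F|))$. The minimum $\phi$ is at most $\lambda$. Since $g$ decreases,
\[
2\Gamma(A,F\setminus A)=b(A)+b(F\setminus A)-b(F)\ge b(A)-\phi\,g(|F|)|A|,
\]
which gives~\eqref{eq:cell1}. By minimality, the right-hand side is at least $b(A)(1-g(|F|)/g(|A|))$. If $|F|\ge2|A|$, this is at least $c\,b(A)(\log2|A|)^{-2}$, and~\eqref{eq:iso} gives~\eqref{eq:cell2}.
\end{proof}

We call $F$ a \emph{cell} of $\mm$ and write $n:=|F|$. By amenability $\lambda$ can be arbitrarily small, and $|\partial F|\le8D\lambda n$. A \emph{large cell} means a cell with $\lambda$ sufficiently small. Then $n$ is as large as we wish, and $F$ contains a ball of any prescribed radius.

\paragraph{The walk.}
Let $F$ be a cell, or let $F=V$ and $n=\infty$. By~\eqref{eq:cell1}, $\pi(y):=\Gamma(y,F)\in[1/3,1]$ for $y\in F$. The \emph{walk in $F$} takes steps according to $\mm$, each conditioned to end in $F$. Its positions $x_0,x_1,\dots$ form a Markov chain with kernel $P(y,z)=\Gamma(y,z)/\pi(y)$, which is reversible with respect to $\pi$ and positive semidefinite. We write $\mathbf P_y$ for the law of the walk from $y$, and $\nu:=\sum_{y\in F}\pi(y)\mathbf P_y$. Under $\nu$ each step has marginal at most $\mm$, so $\tau$ steps have load at most $2\tau\Delta$.

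\begin{lemma}\label{lem:heat}
For $t\le(\log n)^{50}$ we have $P^t(y,z)\le C\exp(-t^{1/50})$. For a large cell and $t\ge(\log n)^{49}$, the ratio of $P^t(y,z)$ to $\pi(z)/\pi(F)$ lies in $[0.9,1.1]$.
\end{lemma}
\begin{proof}
Let $m:=\exp(t^{1/50})/2\le n/2$, $a:=3/m$ and $\phi:=c(\log2m)^{-44}$. If $f\ge0$ has $\ell^1(\pi)$-norm one, then $(f-a)_+$ is supported on at most $m$ points, and its squared $\ell^2(\pi)$-norm is at least $\|f\|^2-2a$. So (F4) with~\eqref{eq:cell2} or~\eqref{eq:iso} gives
\[
\|Pf\|^2\le\langle f,Pf\rangle\le\|f\|^2-\phi(\|f\|^2-2a).
\]
Iterating from $f=\one_y/\pi(y)$ and using Cauchy--Schwarz yields $P^t(y,z)\le3e^{-\phi\lfloor t/2\rfloor}+2a$, which implies the first claim. The second holds because the spectral gap is at least $c(\log n)^{-44}$.
\end{proof}

\paragraph{Norms.}
For a function $\varphi\ge0$ of a walk with $\tau$ steps, let $\|\varphi\|$ be the norm on $\ell^2(\pi)$ of the operator $f\mapsto\big(\mathbf E_y[\varphi f(x_\tau)]\big)_{y\in F}$. For a set $\calE$ of walks put $\|\calE\|:=\|\one_\calE\|$. This norm is monotone and subadditive, with $\|1\|\le1$. It is submultiplicative for products of functions of consecutive segments, and $\|\varphi^\eta\psi^{1-\eta}\|\le\|\varphi\|^\eta\|\psi\|^{1-\eta}$ by H\"older's inequality. Moreover,
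\begin{equation}\label{eq:norm}
\nu(\calE,\ x_0\in A,\ x_\tau\in A')\le\|\calE\|\sqrt{\pi(A)\pi(A')}.
\end{equation}
The next lemma is a converse.

\begin{lemma}\label{lem:norm}
If $\nu(\calE,\ x_0,\dots,x_\tau\in\Omega)\le\theta\,\pi(\Omega)$ for all finite $\Omega\subset F$, then $\|\calE\|\le3(\tau+1)\sqrt\theta$.
\end{lemma}
\begin{proof}
Let $f,g\ge0$ be unit vectors and $w:=\sum_{t\le\tau}P^t(f^2+g^2)$. Applying the assumption to the level sets of $w$ gives $\int_\calE\min_tw(x_t)\,d\nu\le2(\tau+1)\theta$. For every walk,
\[
f(x_0)g(x_\tau)\le\theta^{-1/2}\min_tw(x_t)+\theta^{1/2}\sum_{t\le\tau}\frac{f(x_0)^2g(x_\tau)^2}{w(x_t)},
\]
with $0/0=0$. The $t$-th summand has integral $\sum_v\pi(v)\,P^tf^2(v)\,P^{\tau-t}g^2(v)/w(v)\le1$.
\end{proof}

We now combine this with Lemma~\ref{lem:short}. The result says that, after sprinkling, two positions of a long walk are hardly farther apart than the sum of their displacements over a short time. Here the ambient set must contain all steps of the walk.

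\begin{lemma}\label{lem:merge}
Let $h\ge C$. Let $2t\le\tau$, $\max\{\tau,\Delta,1/\delta\}\le\exp(\log^2h)$, $1\le L\le\sqrt h$ and $e^{-\sqrt h}\le\theta\le1/(10\tau)$. Assume that $P^t\le e^{-h}$, that
\[
\|d_p(x_0,x_t)>L\|\le\theta^6\quad\text{for walks with $t$ steps},
\]
and that $\|\diam_p>L\|\le\theta^6$ for single steps. For a walk with $\tau$ steps, put $\rho_i:=d_p(x_i,x_{i+t})$ if $i+t\le\tau$, and $\rho_i:=d_p(x_i,x_{i-t})$ otherwise. Then
\[
\big\|\,d_{p+\delta}(x_i,x_j)>\rho_i+\rho_j+1\text{ for some }i,j\,\big\|\le\theta .
\]
\end{lemma}
\begin{proof}
Fix a finite $\Omega\subset F$. For $v\in\Omega$ let $\rho(v)$ be the least $\rho$ for which the set $\{z\in\Omega\colon d_p(v,z)\le\rho\}$ has $P^t(v,\cdot)$-mass at least $\theta^6$, with $\rho(v)=\infty$ if there is none. If $\rho(v)$ is finite, that set has at least $e^{3h/4}$ points. Select each point of $\Omega$ independently with probability $e^{-h/2}$, and then add every $v$ whose set was missed. Some outcome is a set $\calT$ with $|\calT|\le2e^{-h/2}|\Omega|$ and $r(v):=\E H_p(v,\calT)\le\rho(v)$ on $\Omega$.

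Consider the walks with all positions in $\Omega$. Those with $\rho_i<\rho(x_i)$ for some $i$ have measure at most $(\tau+1)\theta^6\pi(\Omega)$, by reversibility and the definition of $\rho(v)$. Those with some $\rho_i>L$, or with a step of diameter above $L$, have measure at most $2(\tau+1)\theta^6\pi(\Omega)$ by~\eqref{eq:norm}. On all others, $r(x_i)\le\rho_i$ for every $i$, and $r\le2L$ along the entire path. By Lemma~\ref{lem:short}, those among them that lie in the event of the statement have measure at most $|\calT|\exp(C\sqrt h\log^4h)\le\theta^6\pi(\Omega)$. Lemma~\ref{lem:norm} now bounds the norm by $6(\tau+1)^{3/2}\theta^3\le\theta$.
\end{proof}

\paragraph{The step law of a cell.}
Let $F$ be a large cell of $\mm$ and $T:=\lfloor(\log n)^{50}\rfloor$. Choose two independent uniform points of $F$, and join them by the walk in $F$ with $T$ steps conditioned on these endpoints. Call the law of the resulting path $\mu_F$. By Lemma~\ref{lem:heat}, $\mu_F\le(C/n)\nu$. Using (F1), define
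\[
\mm_F:=\int g_*\mu_F\,dg .
\]
Its kernel is $\Gamma_F(y,z)=n^{-2}\int\one\{y,z\in gF\}\,dg\le1/n$. We claim that $\mm_F$ is a step law of range $T\Delta$; only the boundary condition needs comment. Each edge lies inside $gF$ for a set of $g$ of measure at least $n/2$, since at least half of the vertices of $F$ have all their neighbors in $F$. Also, $|gF\cap A|\,|gF\setminus A|$ is at least $n/(2D)$ times the number of edges of $\partial A$ inside $gF$. Integrating gives the claim.

As the endpoints under $\mu_F$ are independent, two applications of Cauchy--Schwarz show that a function $\varphi$ of one step of $\mm_F$ satisfies, for the walk in $V$,
\begin{equation}\label{eq:cellnorm}
\|\varphi\|^2\le\sup_g\int\varphi(g\gamma)^2\,d\mu_F(\gamma).
\end{equation}
Our bounds will be uniform in $X$, so it will suffice to take $g$ to be the identity.

\subsection{Regular step laws}
Put $\kappa:=10^{-5}$. A step law is \emph{$(\beta,p)$-regular of order $\ell$} if it has range $\ell^{100}$, its kernel is at most $e^{-\ell}$, and, for every everywhere percolating $X$, one step of the walk in $V$ satisfies
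\begin{equation}\label{eq:regular}
\big\|e^{\beta d_p(x_0,x_1)}\big\|\le\exp(\ell^\kappa)\qquad\text{and}\qquad\big\|e^{(\beta/2)\diam_p}\big\|\le\exp(\ell^\kappa).
\end{equation}
It is \emph{locally} $(\beta,p)$-regular if~\eqref{eq:regular} holds with distances computed in the ambient set $B(x_0,\ell^{100})$.

The following proposition is the base of our induction, and it is where the Burton--Keane count enters.

\begin{proposition}\label{prop:base}
For every $p\in(0,1/4)$ there are arbitrarily large $\ell$ for which some step law is $(\ell^{-\kappa},3p)$-regular of order $\ell$.
\end{proposition}
\begin{proof}
Here constants may depend on $p$. Let $\Fol(\lambda)$ be the least size of a nonempty set $A$ with $|\partial A|\le\lambda|A|$. By~\eqref{eq:iso}, $\log\Fol(\lambda)\ge c\lambda^{-1/20}$ for small $\lambda$. Put $T:=\lceil\lambda^{-10^{10}}\rceil$. In Steps 1--3 we find, for arbitrarily small $\lambda$, a step law of range $\lambda^{-200}$ whose walk in $V$ satisfies, for every $X$,
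\begin{equation}\label{eq:start}
\|\diam_{3p}>\lambda^{-3}\|\le1/(3T)\qquad\text{for any number $\tau\le T$ of steps.}
\end{equation}

\emph{Step 1: Good vertices.} A finite set $A$ meets at most $|\partial A|$ components of $X$, as they are infinite. Lemma~\ref{lem:coal} with $\calT=A$ therefore gives
\begin{equation}\label{eq:BK}
\sum_{\{y,z\}\in E,\ y,z\in A}d_p(y,z)\le|\partial A|/p .
\end{equation}
Let $\sigma:=\Fol(24\lambda/p)$. Given a finite set $\Omega$, call $v\in\Omega$ \emph{good} if $\P(|\calC_p(v)\cap\Omega|\ge\sigma)\ge1/2$. We claim that
\begin{equation}\label{eq:bad}
|\partial A|>4\lambda|A|\qquad\text{if $A\subset\Omega$ is nonempty and has no good vertex.}
\end{equation}
Suppose that $|\partial A|\le4\lambda|A|$, and partition $A$ according to the clusters of $\omega_p$. By~\eqref{eq:BK}, the boundaries of the parts have expected total size at most $12\lambda|A|/p$. A part with fewer than $\sigma$ vertices has more than $24\lambda/p$ boundary edges per vertex. So such parts cover at most half of $A$ in expectation, and $A$ has a good vertex.

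There is a set $\calT$ with $|\calT|\le2|\Omega|/\sqrt\sigma$ such that $r:=\E H_p(\cdot,\calT)\le4$ at all good vertices. To see this, select each point of $\Omega$ with probability $\sigma^{-1/2}$. For a good $v$, the selection satisfies $\P(H_p(v,\calT)=0)\ge1/4$ except with probability $4e^{-\sqrt\sigma}$. Add the exceptional vertices to $\calT$.

\emph{Step 2: The case that $\log\Fol(\lambda)>\lambda^{-3}$ for all small $\lambda$.} We use the lazy simple random walk. Let $L:=\lceil\lambda^{-5/2}\rceil$; we may assume $\tau\ge L$. Consider the walks inside a finite set $\Omega$. By~\eqref{eq:bad} and (F4), those that make $L$ consecutive steps without meeting a good vertex have measure at most $T\exp(-c\lambda^{-1/2})|\Omega|$. On the others $r\le L+4$. Since $\log\sigma\ge c\lambda^{-3}$, Lemma~\ref{lem:short} shows that they have $\diam_{2p}\le2L+9$, up to a set of measure $e^{-1/\lambda}|\Omega|$. Lemma~\ref{lem:norm} gives~\eqref{eq:start}.

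\emph{Step 3: The remaining case.} Choose a small $\lambda$ with $\log\Fol(\lambda)\le\lambda^{-3}$. Apply Lemma~\ref{lem:cell} to the lazy simple random walk and a set attaining $\Fol(\lambda)$. We get a cell $Q$ with $c\lambda^{-1/20}\le\log|Q|\le\lambda^{-3}$, in which the number $e(A)$ of edges between $A$ and $Q\setminus A$ satisfies $2e(A)\ge|\partial A|-2\lambda|A|$.

Use Step~1 with $\Omega=Q$, and let $A_u:=\{v\in Q\colon r(v)>u\}$ for $u\ge4$. By~\eqref{eq:bad}, $e(A_u)\ge|\partial A_u|/4\ge\lambda|A_u|$. For neighbors $y,z$ we have $|r(y)-r(z)|\le d_p(y,z)\le1$. So the coarea formula and~\eqref{eq:BK} give
\[
I(u):=\int_u^\infty e(A_w)\,dw\le|\partial A_u|/p+e(A_u)\le(5/p)\,e(A_u).
\]
Since $I'(u)=-e(A_u)$ almost everywhere, $\lambda|A_{u+1}|\le I(u)\le D|Q|e^{-p(u-4)/5}$. With $L:=\log^2(1/\lambda)$, the density of $A_L$ in $Q$ is thus smaller than any fixed power of $\lambda$.

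Paths under $\mu_Q$ have length at most $\lambda^{-150}$, and $\mu_Q\le(C/|Q|)\nu$. Hence Lemma~\ref{lem:short} and $\log\sigma\ge c\lambda^{-1/20}$ give $\mu_Q(\diam_{2p}>2L+1)\le\theta^{12}$, where $\theta:=T^{-2}$. By~\eqref{eq:cellnorm}, this event has norm at most $\theta^6$ for one step of $\mm_Q$. Apply Lemma~\ref{lem:merge} to $\mm_Q$ with $F=V$, $t=1$, $h=\log|Q|$ and $\delta=p$. It shows that a walk with at most $T$ steps has $\diam_{3p}\le4(2L+1)+1$ outside an event of norm at most $\theta+T\theta^6$. This proves~\eqref{eq:start}.

\emph{Step 4: Exponential moments.} Cut a walk with $T$ steps each time that the $d_{3p}$-diameter of the current segment first exceeds $\lambda^{-3}$ at the end of a step. Let $N$ be the number of cuts. Each segment has diameter at most $2\lambda^{-200}=:1/\beta$, and~\eqref{eq:start} gives $\|N\ge k\|\le T^k(3T)^{-k}$. Therefore $\|e^{\beta\diam_{3p}}\|\le\sum_ke^{k+1}3^{-k}\le C$. Put $\ell:=T^{1/50}/2$, so that $\ell^{-\kappa}\le\beta$. By Lemma~\ref{lem:heat}, the concatenation of $T$ steps is the required step law.
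\end{proof}

\paragraph{The cost of a walk.}
Fix a $(\beta,p)$-regular step law of order $\ell$ and a cell $F$. Put $R:=\ell^{100}$ if the law is locally regular, and $R:=\infty$ otherwise. Let the ambient set $\Lambda$ be the $R$-neighborhood of $F$, and let $W:=\ell^\kappa$.

For $q\ge p$, divide a walk in $F$ into consecutive parts of two kinds:
\begin{itemize}
\item a \emph{move} is a single step from $x_i$ to $x_{i+1}$, with charge $1+d_p(x_i,x_{i+1})$, where the distance is computed inside $B(x_i,R)$;
\item a \emph{jump} is any segment from $x_i$ to $x_j$, with charge $Wd_q(x_i,x_j)$, where the distance is computed inside $\Lambda$.
\end{itemize}
Let $\cost_q$ be the least total charge of such a division. It is subadditive under concatenation, nonincreasing in $q$, and at least the $d_q$-distance between the endpoints. We know where the closed edges of a move lie, but not those of a jump. The factor $W$ ensures that the latter are few.

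Multiplying the bounds~\eqref{eq:regular} over $\tau$ steps would lose a factor exponential in $\tau$. The shortcuts remove almost all of this loss.

\begin{proposition}\label{prop:cost}
Let $0<\delta\le1-p$, $\ell\ge\ell_0(G,\delta)$ and $\ell^{-\kappa}\le\beta\le\ell^\kappa$. For the walk in $F$ with $\tau\le(\log n)^{50}$ steps,
\[
\big\|\exp\big((1-\delta)\beta\cost_{p+\delta}\big)\big\|\le e^{s(\tau)}.
\]
Here $s$ is a nondecreasing function that depends only on $\ell$. It satisfies $s(\tau)\le\max\{\ell,\tau^{1/50}\}^{1/40}$, and $s(\tau)=\tau^{o(1)}$ as $\tau\to\infty$.
\end{proposition}
\begin{proof}
\emph{Step 1: Scales.} Start from $T_0=1$, $p_0=p$, $\beta_0=\beta$ and $s_0=3\ell^\kappa$, and define
\begin{gather*}
h_j:=\tfrac12\max\{\ell,T_j^{1/50}\},\qquad k_j:=\lceil h_j^{1/10}\rceil,\qquad\eta_j:=1/\log h_j,\\
T_{j+1}:=k_jT_j,\qquad p_{j+1}:=p_j+\eta_j,\qquad\beta_{j+1}:=(1-\eta_j)^2\beta_j,\qquad s_{j+1}:=W^2\eta_j^{-2}s_j .
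\end{gather*}
After a bounded number of indices we have $T_j\ge\ell^{50}$, and from then on $h_{j+1}\ge h_j^{1.002}$. Thus $\sum_j\eta_j\le C/\log\ell$. For large $\ell$ this gives $p_j\le p+\delta$ and $\beta_j\ge\max\{1-\delta,1/2\}\beta$. Since $W^2\eta_j^{-2}\le k_j^{30\kappa}$, we have $s_j\le3\ell^\kappa T_j^{30\kappa}\le h_j^{1/50}$. For fixed $\ell$ we also have $j=O(\log\log T_j)$, and hence $\log s_j=O((\log\log T_j)^2)$. So $s(\tau):=s_j$, with $j$ minimal such that $T_j\ge\tau$, has the stated properties. It remains to prove by induction that
\begin{equation}\label{eq:ind}
\|\exp(\beta_j\cost_{p_j})\|\le e^{s_j}\qquad\text{for walks with at most $T_j$ steps.}
\end{equation}
For $j=0$ this follows from~\eqref{eq:regular}, since restricting a step to $F$ multiplies norms by at most three. Assume~\eqref{eq:ind} for some $j$ with $T_j\le(\log n)^{50}$, and abbreviate $\eta=\eta_j$.

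\emph{Step 2: Expensive blocks.} First consider a walk consisting of $k$ blocks of $T_j$ steps, where $2\le k\le k_j$. Call a block \emph{expensive} if its $\cost_{p_j}$ exceeds $u:=(s_j+\log k_j)/(\eta\beta_j)$, and \emph{cheap} otherwise. Let $\Sigma$ be the total cost of the expensive blocks. By~\eqref{eq:ind},
\[
\|e^{(1-\eta)\beta_j\Sigma}\|\le(1+e^{s_j-\eta\beta_ju})^k\le e .
\]

\emph{Step 3: Jumping over the cheap blocks.} Apply Lemma~\ref{lem:merge} at parameter $p_j$, with sprinkling $\eta$ and
\[
t=T_j,\qquad h=h_j,\qquad L=h_j^{1/2},\qquad\theta=\exp(-h_j^{1/4}).
\]
Its assumptions follow from Lemma~\ref{lem:heat}, the bound $P\le3e^{-\ell}$, \eqref{eq:ind} and~\eqref{eq:regular}. Let $\calE$ be its exceptional event, so that $\|\calE\|\le\theta$.

Outside $\calE$, the starting points of the first and last cheap blocks, if there are any, are within $d_{p_{j+1}}$-distance $2u+1$. Jumping between them gives $\cost_{p_{j+1}}\le\Sigma+W(3u+1)$. On $\calE$ we use $\cost_{p_{j+1}}\le\Sigma+k_ju$. By H\"older's inequality and Step~2,
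\[
\|\exp(\beta_{j+1}\cost_{p_{j+1}})\|\le e^{1+\beta_jW(3u+1)}+\theta^\eta e^{1+\beta_jk_ju}.
\]
The last term is at most one, because $\beta_jk_ju\le h_j^{1/5}$. Steps left over after the last full block contribute a factor of at most $e^{s_j}$, and walks with fewer than two full blocks have norm at most $e^{2s_j}$. As $2s_j+2+\beta_jW(3u+1)\le s_{j+1}$, the induction is complete.
\end{proof}

\subsection{Improving the exponent}
Call a pair $(\beta,p)$ \emph{attainable} if there are locally $(\beta,p)$-regular step laws of arbitrarily large order. This property is preserved when $p$ increases.

\begin{proposition}\label{prop:improve}\hfill
\begin{enumerate}[(i)]
\item For every $p\in(0,1/4)$ there is $\beta>0$ such that $(\beta,4p)$ is attainable.
\item There is an absolute constant $c_0>0$ such that, if $(\beta,p)$ is attainable, $\delta\le1/4$ and $p+2\delta\le1$, then $((1+\eta/2)\beta,p+2\delta)$ is attainable with $\eta:=c_0\min\{1,\beta\}/\log(1/\delta)$.
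\end{enumerate}
Consequently, for every $p\in(0,1)$ there are attainable pairs $(\beta,p)$ with $\beta$ arbitrarily large.
\end{proposition}
\begin{proof}
\emph{Step 1: Passing to a cell.} Fix a step law to which Proposition~\ref{prop:cost} applies, and denote the exponent and the parameter in its conclusion by $\beta'$ and $q$. We let the cell $F$ become large while the step law stays fixed. Put $T:=\lfloor(\log n)^{50}\rfloor$ and $u_*:=(\log n)^{\kappa/2}$. Both $s:=s(T)$ and $\log T$ are $o(u_*)$.

For $y\in F$ let $u(y)$ be the least $u$ such that the walk with $T$ steps satisfies $\mathbf P_y(\cost_q\le u)\ge0.9$. Applying the operator bound of Proposition~\ref{prop:cost} to the constant function gives
\begin{equation}\label{eq:moment}
\frac1n\sum_{y\in F}e^{2\beta'u(y)}\le Ce^{2s}.
\end{equation}
So some $o\in F$ has $u(o)\le u_*$. Let $O:=\{z\in F\colon d_q(o,z)\le u_*\}$. Then $\mathbf P_o(x_T\in O)\ge0.9$, and Lemma~\ref{lem:heat} gives $\mathbf P_y(x_T\in O)\ge0.7$ for all $y$. Hence the bound
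\begin{equation}\label{eq:gain}
\psi(y):=d_{q'}(y,o)\le(1-\eta)u(y)+2u_*\qquad\text{for all }y\in F
\end{equation}
holds with $\eta=0$ and $q'=q$.

Suppose that~\eqref{eq:gain} holds for some $\eta\in[0,1/2]$ and $q'$, for all $X$. We claim that $\mm_F$ is then locally $(\beta'',q')$-regular of order $\log n$, where $\beta'':=\beta'/(1-\eta)$, provided that $\Lambda\subset B(y,(\log n)^{100})$ for all $y\in F$. Without this proviso it is regular. Indeed, by~\eqref{eq:moment} the average of $e^{2\beta''\psi}$ over $F$ is $e^{O(u_*)}$. A path under $\mu_F$ satisfies
\[
d_{q'}(x_0,x_T)\le\psi(x_0)+\psi(x_T)\qquad\text{and}\qquad\diam_{q'}\le2\max_t\psi(x_t)+2\ell^{100}.
\]
Its endpoints are independent and uniform, and $\mu_F\le(C/n)\nu$. Thus
\begin{equation}\label{eq:cellmoments}
\int e^{2\beta''d_{q'}(x_0,x_T)}\,d\mu_F+\int e^{\beta''\diam_{q'}}\,d\mu_F\le e^{O(u_*)}<\exp\big((\log n)^\kappa\big),
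\end{equation}
and the claim follows from~\eqref{eq:cellnorm}. The proviso holds for large cells whenever $R$ is finite, since any two points of $F$ are within graph distance $T\ell^{100}$.

\emph{Step 2: Proof of (i).} Apply Step~1 to a step law from Proposition~\ref{prop:base}, using Proposition~\ref{prop:cost} with sprinkling $p/2$. This yields $\beta'>0$ and cells $F$, with $\log n$ arbitrarily large, for which~\eqref{eq:cellmoments} holds in the ambient set $V$ at parameter $7p/2$. Fix one such cell.

If distances are computed inside $B(x_0,R')$, the left-hand side of~\eqref{eq:cellmoments} depends on finitely many edges of $X$, and it decreases to its previous value as $R'\to\infty$. The everywhere percolating sets form a compact subset of $\{0,1\}^E$, being those that meet $\partial A$ for every finite nonempty $A$. So the strict inequality~\eqref{eq:cellmoments} holds with one finite $R'$ for all $X$. Proposition~\ref{prop:cost} and Step~1 make no use of the size of $R$. We may therefore apply them to $\mm_F$ with $R=R'$, again with sprinkling $p/2$. This produces locally regular step laws of arbitrarily large order at parameter $4p$, with a fixed exponent.

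\emph{Step 3: Many disjoint routes.} For (ii), take a locally $(\beta,p)$-regular law of large order, and apply Proposition~\ref{prop:cost} with $\min\{\delta,\eta/4\}$ in place of $\delta$. Since $(1-\eta/4)/(1-\eta)\ge1+\eta/2$, it suffices to prove~\eqref{eq:gain} with $q'=q+\delta$. By Step~1 we only need to consider $y$ with $u:=u(y)\ge u_*$.

Let $g(v):=\sum_{t\le T}P^t(y,v)$, and let $Z$ be the set of points of $F$ within graph distance $3R$ of $\{g\ge e^{-\beta'u/2}\}$. Then $|Z|\le(T+1)\Vol(3R)e^{\beta'u/2}$. By~\eqref{eq:norm} and Proposition~\ref{prop:cost}, the $\mathbf P_y$-probability that some initial segment of the walk ends in $Z$ and costs more than $u/2$ is at most
\[
(T+1)\,e^{s-\beta'u/2}\sqrt{3|Z|}\le0.1 .
\]
Call a walk with $T$ steps \emph{admissible} if it has no such segment, costs at most $u$, and ends in $O$. This has probability at least $1/2$.

Fix an optimal division of each admissible walk, and call a move \emph{late} if it ends outside $Z$. By optimality, the parts up to and including the last move that is not late have total charge at most $u/2$. A further walk from $y$ has a position within distance $3R$ of the end of a given late move with probability at most $\Vol(3R)e^{-\beta'u/2}$. We can therefore choose $m:=\lceil e^{\beta'u/4}\rceil$ admissible walks, one after another, such that the balls $B(x_t,R)$ of late moves belonging to different walks are disjoint.

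\emph{Step 4: Sprinkling shortens one route.} If the late moves of one of these walks have total charge at most $u/4$, then $d_q(y,o)\le u/2+u/4+u/W+u_*$, which suffices. Assume otherwise.

For the $i$-th walk let $\Sigma_i$ be the sum of $1+H_p$ over its moves, computed in their balls, and of $H_q$ over its jumps. Let $Y_i$ be the contribution of the late moves. Then $\E\Sigma_i\le u$ and $\E Y_i\ge u/4$, while $\|Y_i\|_{L^2}\le C\,\E Y_i$ by the remark after~\eqref{eq:tail}. The Paley--Zygmund inequality gives $\P(Y_i\ge u/8)\ge c$, with $c$ absolute.

Put $k:=\lfloor\beta'u/(8\log(1/\delta))\rfloor$, and add an independent percolation of density $\delta$. Choose $H_p$-geodesics for all late moves. For each walk, list $k$ distinct closed edges on these geodesics; if there are fewer, complete the list with independent dummy edges. Call the walk \emph{lucky} if the new percolation opens its entire list. The lists are disjoint. So the walks are lucky independently, with probability $\delta^k\ge m^{-1/2}$, and these events are independent of the labels $(U_e)$.

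With probability at least $1/2$ some walk is lucky. Follow the first lucky walk, or the first walk if there is none, and continue from its endpoint to $o$. Along a lucky walk we cross at most $\Sigma_i-\min\{k,Y_i\}$ closed edges. Hence
\[
d_{q+\delta}(y,o)\le u-\tfrac c2\min\{k,u/8\}+u_* ,
\]
which implies~\eqref{eq:gain} if $c_0$ is small. This proves (ii).

For the last assertion, start at parameter $p/2$ by (i), and apply (ii) with $\delta=p/(8j^2)$ for $j=1,2,\dots$. The parameters stay below $p$. The exponents tend to infinity, because $\sum_j1/\log(8j^2/p)$ diverges.
\end{proof}

\subsection{Growth of clusters}\label{sec:final}
Fix $\eps\in(0,1]$ and put $p:=\eps/2$, $\delta:=\eps/4$ and $q:=p+\delta$. By Proposition~\ref{prop:improve} we can choose an attainable pair $(\beta,p)$ with $\beta':=(1-\delta)\beta\ge500\log(1/\delta)$. Fix a locally $(\beta,p)$-regular step law of sufficiently large order $\ell$, so that $R=\Delta=\ell^{100}$. Let $F$ be any sufficiently large cell. The ambient set $\Lambda$, its $R$-neighborhood, is now finite. Put
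\[
\sigma_0:=\exp(\ell^{10^5})\qquad\text{and}\qquad L_0:=\lceil20W^{-1}\log\sigma_0\rceil\le(\log\sigma_0)^{1-10^{-11}}.
\]

\begin{lemma}\label{lem:ball}
For every $v\in F$ we have $\P(|K_q(v,L_0)\cap F|\ge\sigma_0)\ge3/4$.
\end{lemma}
\begin{proof}
\emph{Step 1: Squaring the size.} Let $S\subset F$ have size $\sigma\in[\exp(\ell^{200}),\sigma_0]$. We claim that, with probability at least $1/2$, at least $\sigma^2$ points $z\in F$ satisfy $H_q(S,z)\le W^{-1}\log\sigma$.

Start the walk in $F$ from a uniform point of $S$, and write $\mathbf P$ for its law. Put $T:=\lceil(10\log\sigma)^{50}\rceil$, so that $s(T)\le\log\sigma$. By reversibility, $g(z):=\sum_{t\le T}\mathbf P(x_t=z)\le3(T+1)/\sigma$. The set $Z:=\{g\ge\sigma^{-4}\}$ contains $S$ and has at most $(T+1)\sigma^4$ points. By Lemma~\ref{lem:heat}, the walk leaves $Z$ by time $T$ with probability at least $0.9$. By~\eqref{eq:norm} and Proposition~\ref{prop:cost}, the probability that an initial segment of at most $T$ steps ends in $Z$ and costs more than $4\log\sigma/\beta'$ is at most
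\[
(T+1)(3/\sigma)\,e^{s(T)}\sigma^{-4}\sqrt{\sigma|Z|}\le0.1 .
\]
One further step costs at most $\Delta+1$. So, with probability at least $1/2$, the walk stopped on leaving $Z$ has at most $T$ steps and costs at most $u:=5\log\sigma/\beta'$. Let $\mu$ be its law conditioned on this event, and fix an optimal division of each such walk $\gamma$.

Let $A_\gamma$ be the event that the endpoints of each move of $\gamma$ are connected in $\omega_q$ within its ball. By Jensen's inequality, $\P(A_\gamma)\ge\delta^u\ge\sigma^{-1/2}$. Let $A'_\gamma$ be the event that the $H_q$-distances across the jumps sum to at most $W^{-1}\log\sigma$. Then $\P(A'_\gamma\mid A_\gamma)\ge0.99$ by the inequalities of Markov and Harris. Consider
\[
Y:=\int\frac{\one_{A_\gamma}}{\P(A_\gamma)}\,d\mu(\gamma)\qquad\text{and}\qquad Y':=\int\frac{\one_{A_\gamma\cap A_\gamma'}}{\P(A_\gamma)}\,d\mu(\gamma).
\]
Two independent samples from $\mu$ have positions within distance $2R$ of each other with probability at most $6(T+1)^2\Vol(2R)/\sigma\le\sigma^{-0.9}$. Otherwise their events $A_\gamma$ are independent. Thus $Y$ has mean one and variance at most $\sigma^{-0.4}$, while $\E(Y-Y')\le0.01$. Hence $\P(Y'\ge1/4)\ge1/2$. The walks with a given endpoint contribute at most $2\sigma^{-7/2}$ to $Y'$, since the endpoint lies outside $Z$. The claim follows.

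\emph{Step 2: Iteration.} By Lemma~\ref{lem:heat}, more than $\exp(\ell^{200})$ points of $F$ can be reached from $v$ by paths in $\Lambda$ of length at most $\ell^{11000}$. Now increase the radius $a$ of $K_q(v,a)$ in rounds. Suppose that the current ball contains $\sigma$ points of $F$. By Step~1 and~\eqref{eq:fresh}, increasing $a$ by $1+\lfloor W^{-1}\log\sigma\rfloor$ yields $\sigma^2$ points with conditional probability at least $1/2$. We repeat this until it succeeds, and then replace $\sigma$ by $\sigma^2$. The expected radius at which the size $\sigma_0$ is reached is at most $5W^{-1}\log\sigma_0$, and Markov's inequality concludes.
\end{proof}

Since $L_0$ is much smaller than $\log\sigma_0$, Lemma~\ref{lem:rewire} can now be used from every starting point. Put
\[
\sigma_{i+1}:=\sigma_i^{1.1},\qquad q_0:=q,\qquad q_{i+1}:=q_i+1/\log\sigma_i .
\]
Note that $\sum_{j\ge i}1/\log\sigma_j=11/\log\sigma_i$, so all $q_i$ are smaller than $\eps$. Let $I$ be the first index with $\sigma_I>n^{0.6}$.

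\begin{lemma}\label{lem:grow}\hfill
\begin{enumerate}[(i)]
\item Let $i<I$, $v\in F$ and $a\ge0$. Given that $|K_{q_i}(v,a)\cap F|\ge\sigma_i$, the probability that $|K_{q_{i+1}}(v,a)\cap F|<\sigma_{i+1}$ is at most $1/\log\sigma_i$.
\item Let $v,v'\in F$. Given that $\calC_{q_I}(v)$ and $\calC_{q_I}(v')$ each contain at least $\sigma_I$ points of $F$, the probability that $v'\notin\calC_{q_{I+1}}(v)$ is at most $1/\log\sigma_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $i$, regarding (ii) as the case $i=I$. Write $\sigma:=\sigma_i$. Lemma~\ref{lem:ball} and the previous cases give
\begin{equation}\label{eq:uniform}
\P(|K_{q_i}(z,L_0)\cap F|\ge\sigma)\ge1/2\qquad\text{for all }z\in F.
\end{equation}

\emph{Step 1: Terminals.} In (i), condition on $S:=K_{q_i}(v,a)$, and let $X'$ be $\omega_{q_i}$ together with all edges inside the connected set $S$. In (ii), condition on the two clusters, let $S$ be their union, and let $X':=\omega_{q_i}$. Let $\calT_0$ contain each point of $F$ independently with probability $\sigma^{-0.9}$, and form $\calT$ by adding $v$, and in (ii) also $v'$. We apply Section~\ref{sec:rewire} to $X'$, with sprinkling $1/\log\sigma$.

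Fix $z\in F$. By~\eqref{eq:uniform}, the set $\calT_0$ satisfies $\P(H_{q_i}(z,\calT_0)\le L_0\mid\calT_0)\ge1/4$ except with probability $4\exp(-\sigma^{0.1})$. By~\eqref{eq:tail} and~\eqref{eq:fresh}, the conditional probability given $S$ that $z$ is separated from $\calT$ by more than $k(L_0+1)$ edges outside $X'$ is then at most $(3/4)^k+4\exp(-\sigma^{0.1})$.

Take $k:=\lceil(\log\log\sigma)^2\rceil$ and $L:=(k+1)(L_0+1)$, and note that $\Delta\le L_0$. Any fixed walk in $F$ with at most $(2\log\sigma)^{50}$ steps then satisfies the assumption of Lemma~\ref{lem:rewire}, except with probability $1/(2\log\sigma)$. By the bound on $L_0$, the constant of that lemma satisfies $M\le\sigma^{0.01}$.

\emph{Step 2: Proof of (i).} Run an independent walk for $T:=\lfloor(1.5\log\sigma)^{50}\rfloor$ steps from a uniform point of $S\cap F$. Its law has load at most $6T\Delta/\sigma$. Since $\sigma\le n^{0.6}$, Lemma~\ref{lem:heat} gives $P^T\le C\sigma^{-1.5}$. Apply Lemma~\ref{lem:rewire}(ii) with $o=v$ and $N:=\lceil\sigma^{0.3}\rceil$, and average over the walk and the terminals.

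The set $\calT_0$ is independent of the configuration. So a cluster of $v$ with more than $\sigma^{1.3}$ points in $F$ has at most $N$ terminals with probability at most $\sigma^{-1}$. A smaller cluster contains $x_T$ with probability at most $C\sigma^{-0.2}$. Using Lemma~\ref{lem:coal} for the junctions, we find that the cluster of $v$ after sprinkling has at most $N$ terminals with probability at most
\[
\frac1{2\log\sigma}+M\big(C\sigma^{-0.2}+6T\Delta N/\sigma\big).
\]
By Markov's inequality, the probability that it has more than $N$ terminals but fewer than $\sigma^{1.1}$ points in $F$ is at most $\sigma^{-0.1}$. Every vertex of this cluster is joined to $S$ by edges of $\omega_{q_i}$ and sprinkled edges, so under the natural coupling it lies in $K_{q_{i+1}}(v,a)$. This proves (i).

\emph{Step 3: Proof of (ii).} Choose subsets $A,A'\subset F$ of the two clusters, each of size $\lceil\sigma\rceil$. Let $T:=\lfloor(\log n)^{50}\rfloor$, and condition $\nu$ on $x_0\in A$ and $x_T\in A'$. By Lemma~\ref{lem:heat} this event has measure at least $c\sigma^2/n$. Every step is at least $(\log n)^{49}$ steps away from one of the two ends, so the same lemma shows that its conditional law is at most $(C/\sigma)\mm$. The load is therefore at most $CT\Delta/\sigma$. Also $\E|\calT|\le2+n\sigma^{-0.9}\le\sigma^{0.8}$.

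Both ends of the walk are connected to terminals in $X'$. By Lemma~\ref{lem:rewire}(i) and Lemma~\ref{lem:coal}, the probability that $v$ and $v'$ remain disconnected is at most $1/(2\log\sigma)+CMT\Delta\,\sigma^{-0.2}\le1/\log\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:slow} we may assume~\eqref{eq:iso}. Fix $v,v'\in V$ and an index $i$. Choose the cell $F$ so large that $I>i$ and that a translate of $F$ contains $B(v,\sigma_i)\cup B(v',\sigma_i)$. Applying an automorphism to $X$, $v$ and $v'$, we may assume that $F$ itself contains these balls.

As the components of $X$ are infinite, the clusters $\calC_{q_i}(v)$ and $\calC_{q_i}(v')$ each contain at least $\sigma_i$ points of $F$. Apply Lemma~\ref{lem:grow}(i) with $a=0$ to both vertices at the indices $i,\dots,I-1$, and then Lemma~\ref{lem:grow}(ii). This shows that $v$ and $v'$ are connected in $\omega_\eps$ with probability at least $1-22/\log\sigma_i$. Letting $i\to\infty$ completes the proof, since $V$ is countable.
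\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
One direction is Theorem~\ref{thm:main}. If $G$ is nonamenable, it has a spanning forest with infinite components that remains disconnected after a sufficiently sparse sprinkling; see~\cite{BLPS} and the discussion before Question~3 in~\cite{BT}. If $G$ has more than one end, take a minimal finite set of edges whose removal leaves two infinite components, and let $X$ be its complement. By minimality $X$ has no finite component. For $\eps<1$ all the removed edges stay closed with positive probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
By transitivity we may fix $v$. For each $R$, the probability in the statement is a continuous function on the compact space of everywhere percolating sets $X$. By Theorem~\ref{thm:main} these functions increase to one as $R\to\infty$, and by Dini's theorem the convergence is uniform.
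\end{proof}

\subsection*{Disclosure of AI use.}
This paper was written by an AI system and has not been refereed.

\end{document}
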